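\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{replacements}[theorem]{Replacements}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\DeclareMathOperator{\Dom}{dom}
\DeclareMathOperator{\enc}{enc}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tL}{\mathsf{L}}
\newcommand{\tR}{\mathsf{R}}
\newcommand{\tH}{\mathsf{H}}
\newcommand{\move}{\mathsf{move}}
\newcommand{\kil}{\mathsf{kill}}
\newcommand{\noi}{\noindent}

\begin{document}

\begin{center}
{\Large\textbf{Growth rates of finitely presented graded algebras\\[1mm]
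as compression rates}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noi\textbf{Abstract.}
We determine which real numbers are exponential growth rates of finitely
presented graded algebras. We build the desired number into the algebra as a
compression rate, and we interpret the Hilbert series as a partition function, as
in Tadaki's statistical mechanical reading of algorithmic information theory. It
turns out that a number $\alpha\ge1$ occurs if and only if it is
right-computable, and that quadratic relations suffice over every field. We
also determine the possible exponents of subexponential growth. As a
consequence, the residual entropies of translation-invariant frustration-free
quantum spin chains are exactly the nonnegative right-computable numbers. They
include $1-\Omega$ and Tadaki's fixed points on compression rate.
\end{quotation}

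\begin{quotation}
\noi\textit{Key words\/}:
quadratic algebra, Hilbert series, growth rate, compression rate,
Chaitin's $\Omega$, fixed point theorem, residual entropy
\end{quotation}

\section{Introduction}

The basic numerical invariant of a graded algebra $A=\bigoplus_nA_n$ is the
sequence $\dim A_n$. If $A$ is infinite-dimensional and generated by finitely
many elements of degree one, then the limit
\[
  \omega(A)=\lim_{n\to\infty}(\dim A_n)^{1/n}
\]
exists. It is called the \textit{growth rate} of $A$. Without a restriction on
the relations, the possible growth functions are known from the work of Bell and
Zelmanov \cite{BZ21}. The finitely presented case is much less understood.
Govorov \cite{G72} proved that finitely many monomial relations give a rational
Hilbert series, and hence an algebraic growth rate, and he conjectured that
rationality holds for every finite graded presentation. Shearer \cite{S80}
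refuted the conjecture, and Anick \cite{A85} showed that natural questions about
these series are undecidable. See \cite{U95,PP05} for the history. These results
leave the following question open:
\begin{quote}
Which real numbers are growth rates of finitely presented graded algebras?
\end{quote}

The analogous question in symbolic dynamics has been answered. The entropies of
shifts of finite type were characterized in dimension one by Lind \cite{L84}.
In dimension two and higher, Hochman and Meyerovitch \cite{HM10} proved that they
are the nonnegative right-computable numbers. Recently, Bodart and Osin
\cite{BO24} found finitely presented groups, and thus ungraded algebras, whose
growth rate is not computable. Their proof depends on an undecidable word
problem. In a finitely presented graded algebra, however, the word problem is
decidable and every $\dim A_n$ can be computed. We know of no earlier graded
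example with a noncomputable growth rate.

The question can be phrased in terms of the work of Tadaki \cite{T02,T08}. He treated the sum
\begin{equation}\label{ZT}
  Z(T)=\sum_{p\in\Dom U}2^{-\abs{p}/T}
\end{equation}
over the programs of an optimal computer $U$ as a partition function. He found
that the temperature $T$ acts as a compression rate, and that the solution of an
equation $Z(T)=r$ with computable $r$ can be approximated from above but not from
below. To carry this picture over to algebras we make the following substitutions.

\begin{replacements}\label{repl}\hfill
\begin{enumerate}
  \item A monomial basis of $A$ takes the place of $\Dom U$.
  \item The degree of a monomial takes the place of the length of a program.
\end{enumerate}
\end{replacements}

\noi
Then \eqref{ZT} becomes the Hilbert series of $A$. Its critical temperature is
$1/\log_2\omega(A)$, and $\log_2\omega(A)$ is the compression rate of the most
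complex basis monomials. Our construction prescribes this
rate through upper approximations. We let monomials carry free bits,
and we arrange that each new approximation lowers the permitted density of these
bits on a larger scale. The outcome is a complete answer to the question.

\begin{quote}
\textit{Over any field, a real number $\alpha\ge1$ is the growth rate of a
finitely presented graded algebra if and only if $\alpha$ is right-computable.
The algebra can be taken to be quadratic.}
\end{quote}

The difficulty is to enforce infinitely many density bounds by finitely many
homogeneous relations. A machine that checks a bound must be written on the word
itself. Every factor of a nonzero word is nonzero, so the machine's work space
gives rise to nonzero words that it has not checked, and these may grow faster
than the intended ones. We avoid this by making the relations simulate a system of
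relations of the same kind on a larger scale, in such a way that work space can be
erased at every level, except near the two ends of a word.

Several ingredients are borrowed. Self-simulation is due to G\'acs \cite{G01},
and we follow the form given to it for tilings by Durand, Romashchenko, and Shen
\cite{DRS12}. Placing free symbols on a set of controlled density is the method
of \cite{HM10}. Identifying the successive configurations of a clocked reversible
computation is the idea of the Feynman--Kitaev construction \cite{KSV02}.
Aperiodic hierarchical structure was imposed by finitely many semigroup relations,
in a different way, by Ivanov-Pogodaev and Kanel-Belov \cite{IK14}. Our
contribution is a self-simulating quadratic presentation in which the nonzero
elements can be counted.

After the preliminaries, we carry out the construction in Section~\ref{constr}.
In Section~\ref{rate} we derive the characterization of growth rates. There we
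also determine the exponents $\beta$ of growth $2^{n^\beta}$. Finitely presented
algebras with $\beta=d/(d+1)$ were given by Ko\c{c}ak \cite{K17}; we obtain, among
others, every computable $\beta\in(0,1)$. In Section~\ref{fixed} we realize
Tadaki's fixed points as compression rates of algebras. Finally, in
Section~\ref{spin} we translate the results to quantum spin chains.

\section{Preliminaries}\label{prelim}

We write $\N=\{0,1,2,\dots\}$ and $\N^+=\N\setminus\{0\}$. The length of a word
$w$ is $\abs{w}$, and all logarithms are to base two. A real number is
\textit{right-computable} if it is the infimum of a computable sequence of
rationals. It is \textit{left-computable} if its negative is right-computable,
and \textit{computable} if it is both.

\subsection{Algorithmic information theory}

Fix an optimal prefix-free computer $U$, and let $H(w)$ be the length of a
shortest program for $w$. Chaitin's number $\Omega=Z(1)$ is left-computable and
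not computable \cite{C75}. If $T_n$ denotes the first $n$ binary digits of
$T\in(0,1)$, then $\lim_nH(T_n)/n$, when it exists, is the \textit{compression
rate} of $T$.

\begin{theorem}[Tadaki {\cite[Theorem 5.1]{T08}}]\label{tadaki}
Let $T\in(0,1)$, and suppose that $Z(T)$ is computable. Then $T$ is
right-computable, is not left-computable, and has compression rate $T$.\qed
\end{theorem}

We also use the Cook--Levin theorem in its succinct form
(see \cite[Chapters 8 and 20]{P94}). It holds because each clause describing the
computation table of a machine is determined by a position in the table, the
transition rules, and the input.

\begin{theorem}\label{cook}
There are a constant $c\in\N^+$ and an algorithm with the following property.
Let $e$ describe a one-tape Turing machine, let $w$ be a binary word, and let
$\ell,\tau\in\N^+$ satisfy $\tau\ge\abs{e}+\abs{w}+\ell$. Then there is a
conjunction $\varphi$ of at most $\tau^c$ clauses of three literals, in $\ell$
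input variables and at most $\tau^c$ auxiliary variables, such that:
\begin{enumerate}
  \item An assignment $z$ of the input variables extends to a satisfying
    assignment if and only if the machine accepts $wz$ within $\tau$ steps.
  \item Given $e,w,\ell,\tau,j$, the algorithm outputs the $j$th clause, or reports
    that there is none, in time polynomial in $\abs{e}+\abs{w}+\ell+\log\tau$.\qed
\end{enumerate}
\end{theorem}

\subsection{Algebras and rewriting systems}

Algebras are associative and unital over an arbitrary fixed field $K$, and each
comes with a finite generating set. Let $\gamma_A(n)$ be the dimension of the span
of all products of at most $n$ generators. This function is submultiplicative, so
\begin{equation}\label{fekete}
  \omega(A):=\lim_{n\to\infty}\gamma_A(n)^{1/n}=\inf_{n\ge1}\gamma_A(n)^{1/n}.
\end{equation}
The growth rate of a monoid is that of its monoid algebra. Our graded algebras
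are generated in degree one. For them $\gamma_A(n)=\sum_{i\le n}\dim A_i$, and in
the infinite-dimensional case \eqref{fekete} agrees with the definition in the
introduction. An algebra is \textit{quadratic} if it is defined by homogeneous
relations of degree two.

\begin{definition}[system]
A \textit{system} is a triple $(\Sigma,P,R)$, where $\Sigma$ is a finite alphabet,
$P\subset\Sigma^2$, and $R\subset\Sigma^2\times\Sigma^2$. A \textit{move} replaces a
factor $X$ of a word by $Y$, where $(X,Y)\in R$ or $(Y,X)\in R$. Words connected by
moves are \textit{equivalent}. A word is \textit{legal} if all its factors of
length two lie in $P$. It is \textit{alive} if every word equivalent to it is
legal.\qed
\end{definition}

Words of length at most one are alive, and so is every factor of an alive word.
The \textit{algebra of a system} is generated by $\Sigma$, with the relations
\begin{equation}\label{relations}
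  X=0\quad(X\in\Sigma^2\setminus P),\qquad\qquad X=Y\quad((X,Y)\in R).
\end{equation}
It is quadratic. In each degree its ideal of relations is spanned by the illegal
words and the differences of equivalent words. Hence the equivalence classes of
alive words form a basis.

\section{Quadratic algebras with a prescribed number of free bits}\label{constr}

A function $m\colon\N\to\N^+$ is an \textit{allowance} if $m(j)$ can be computed in
time polynomial in $j$ and $m(j+1)\le2m(j)$ for all $j$. One should think of
$m(j)$ as the number of free bits permitted in a word of length $2^j$. The results
of this paper rest on the following theorem.

\begin{theorem}\label{realize}
For every allowance $m$ there is a system whose algebra $A$ is
infinite-dimensional and has the following properties.
\begin{enumerate}
  \item $\log\omega(A)=\lim_{j\to\infty}m(j)/2^j$.
  \item If $m$ is nondecreasing, then
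    $\log\log\gamma_A(n)=\log m(\lfloor\log n\rfloor)+O(\sqrt{\log n})$.\qed
\end{enumerate}
\end{theorem}

We construct systems $(\Sigma_k,P_k,R_k)$ for all \textit{levels} $k\ge k_0$, each
simulating the next. They depend on the integer $k_0$ and on a description $e$ of a
one-tape Turing machine. Both parameters are arbitrary for now and are chosen in
Lemma~\ref{diagonal}. Put
\[
  B_k=2^k,\qquad s_k=k^3,\qquad \lambda_k=\sum_{k_0\le i<k}i,\qquad
  L_k=2^{\lambda_k},\qquad m_k=m(\lambda_k).
\]
Then $L_{k_0}=1$, $L_{k+1}=B_kL_k$, and $m_{k+1}\le B_km_k$. The \textit{budget}
$b(u)$ of $u\in\{0,1\}^{s_k}$ is the integer written in its first $k^2$ bits. Let
\[
  \Sigma_k=\{u\in\{0,1\}^{s_k}\mid b(u)\le m_k\}.
\]
The budget of a word is the sum of the budgets of its letters.

\subsection{The rules of one level}

Fix $k\ge k_0$ and write $B=B_k$ and $s'=s_{k+1}$. A letter of level $k+1$ will be
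stored, one bit per letter, in a block of $B$ letters of level $k$. To apply a
rule of level $k+1$, a head locks two adjacent blocks, guesses the result together
with a certificate, and tests the certificate. We describe the test first.

Let $\kappa\in\{\move,\kil\}$, and let $\langle e,k_0,k,\kappa\rangle$ be a
standard self-delimiting code in which $k_0$ and $k$ are written in unary. Apply
Theorem~\ref{cook} to $e$ with
\[
  w=\langle e,k_0,k+1,\kappa\rangle,\qquad \ell=4s',\qquad
  \tau=\tau_k:=2^{\lfloor(k-1)/c\rfloor}.
\]
This gives a formula $\varphi_\kappa(X,Y,C)$, where $X$ and $Y$ consist of $2s'$
input variables each and $C$ consists of at most $B/2$ auxiliary variables. By
repeating a clause we assume that there are exactly $B/2$ clauses.

Consider positions $0,\dots,2B-1$, each holding three bits named $x$, $y$, and
$z$. We store $X$ in the $x$-bits at the positions $1,\dots,s'$ and
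$B+1,\dots,B+s'$. We store $Y$ in the $y$-bits at the same positions, and $C$ in the
$z$-bits at the positions $1,\dots,B/2$. A head carries a \textit{register}
$r\in(\Z/2)^3\times\Z/B$, made of three bits and a counter. For each clause in
turn, it travels from position $2B-1$ to position $0$ and back, one position per
step, and acts as follows.
\begin{itemize}
  \item On leaving a position that stores the variable of the $i$th literal of
    the current clause, it adds the value of that variable to the $i$th register bit.
  \item On leaving position $0$, it adds $1$ to the counter if the three register
    bits, read as the values of these variables, falsify the clause.
\end{itemize}
The test lasts $D=B(2B-1)$ steps. Let $p(t)$ be the position of the head at time
$t$, so that $p(0)=p(D)=2B-1$. The stored bits never change, and each step permutes
the possible values of the register. In each round trip a variable is added once
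before and once after the visit to position $0$. So a test started with $r=0$ ends
with three zero bits and with the number of false clauses in the counter. Therefore
\begin{equation}\label{test}
  \text{a test started with $r=0$ ends with $r=0$}
  \iff \varphi_\kappa(X,Y,C)\text{ is true}.
\end{equation}

\begin{definition}[cell]\label{cell}
A \textit{cell} of level $k$ consists of the following data.
\begin{enumerate}
  \item Three \textit{static fields}: an \textit{address} $a$ with $0\le a<B$, a
    \textit{parent budget} $b^+$ with $0\le b^+\le m_{k+1}$, and the budget
    \[
      b=\lfloor(a+1)b^+/B\rfloor-\lfloor ab^+/B\rfloor .
    \]
  \item A status. An \textit{idle} cell holds one bit. A \textit{locked} cell holds
    a position $p\in\{a,a+B\}$, three bits $x,y,z$, and a tag $\tL$, $\tR$, or $\tH$.
    The tag is not $\tR$ if $p=0$, and is not $\tL$ if $p=2B-1$. Unless
    $1\le a\le s'$, the bit of an idle cell and the bits $x,y$ of a locked cell are $0$.
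  \item A cell with tag $\tH$ is a \textit{head}. It holds an \textit{orientation}
    $o\in\{x,y\}$ and a \textit{purpose} $\kappa\in\{\move,\kil\}$. Either it is
    \textit{opening} and $p\le2B-2$, or it is \textit{running}. A running head also
    holds a register $r$ and a time $t\in\{0,\dots,D\}$ with $p=p(t)$.\qed
\end{enumerate}
\end{definition}

These data take $O(k^2)$ bits. We write them in a fixed format of $s_k$ bits, with
$b$ in the first $k^2$ bits. Since $b\le\lceil m_{k+1}/B\rceil\le m_k$, cells are
letters of $\Sigma_k$. A cell is \textit{faulty} in each of the following cases.
\begin{itemize}
  \item[(F1)] It is idle, $1\le a\le(k+1)^2$, and its bit differs from the $a$th bit
    of $b^+$, where $b^+$ is written with $(k+1)^2$ bits.
  \item[(F2)] It is a running head with $t=0$ and $r\ne0$.
  \item[(F3)] It is a running head with $t=D$, $r=0$, $\kappa=\kil$, and $o=x$.
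\end{itemize}
A cell is \textit{left-linked} if it is locked and $p>0$. It is
\textit{right-linked} if it is locked, $p<2B-1$, and it is not an opening head.

\begin{definition}[legal pairs]
A word $uv$ belongs to $P_k$ if the following hold.
\begin{enumerate}
  \item $u$ and $v$ are cells, and neither is faulty.
  \item $a(v)\equiv a(u)+1\pmod B$, and $b^+(v)=b^+(u)$ if $a(v)\ne0$.
  \item $u$ is right-linked if and only if $v$ is left-linked. In that case
    $p(v)=p(u)+1$, and their tags are $\tL\tL$, $\tL\tH$, $\tH\tR$, or $\tR\tR$.\qed
\end{enumerate}
\end{definition}

\begin{definition}[moves]
The set $R_k$ consists of the following replacements of two cells by two cells.
Faulty cells are permitted. The static fields of each cell stay unchanged, as do
all data not mentioned.
\begin{itemize}
  \item[(M1)] The left cell is idle with address $0$. It becomes an opening head at
    position $0$, with any $o$, $\kappa$, and $z$.
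  \item[(M2)] The left cell is an opening head at position $p$, and the right cell
    is idle with address congruent to $p+1$ modulo $B$. The left cell gets the tag
    $\tL$. The right cell becomes a head at position $p+1$ with the same $o$ and
    $\kappa$. Its bit named by $o$ equals its former bit, and its other two bits are
    arbitrary, subject to Definition~\ref{cell}. The new head is opening if
    $p+1<2B-1$. Otherwise it is running, with $t=0$ and $r=0$.
  \item[(M3)] One cell is a running head at a time $t<D$, and the other is locked at
    position $p(t+1)$. Either $p(t+1)<p(t)$ and the tags change from $\tL\tH$ to
    $\tH\tR$, or $p(t+1)>p(t)$ and they change from $\tH\tR$ to $\tL\tH$. The new head
    has the same $o$ and $\kappa$, the time $t+1$, and the register produced by this
    step of the test for $\varphi_\kappa$.
  \item[(M4)] The right cell is a running head with $t=D$, $r=0$, and
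    $\kappa=\move$. Its orientation is reversed.\qed
\end{itemize}
\end{definition}

These definitions presuppose the following size conditions at level $k$: the
numbers $m_k$ and $m_{k+1}$ are less than $2^{k^2}$, a cell fits in $s_k$ bits,
$s'\le B-2$, and $\tau_k\ge\abs{e}+\abs{w}+\ell$. If one of them fails, we put
$P_k=R_k=\emptyset$.

\subsection{Each level simulates the next}

\begin{lemma}\label{diagonal}
One can choose $e$ and $k_0$ so that, at every level $k\ge k_0$, the size conditions
hold and
\begin{align*}
  \exists C\ \varphi_{\move}(X,Y,C)&\iff(X,Y)\in R_{k+1},\\
  \exists C\ \varphi_{\kil}(X,Y,C)&\iff X\notin P_{k+1}.
\end{align*}
\end{lemma}

\begin{proof}
Deciding membership in $P_k$ or $R_k$ requires only the values $m_k$ and $m_{k+1}$,
arithmetic on numbers of $O(k^3)$ bits, and one clause of $\varphi_\kappa$. It does
not require running the machine $e$. By Theorem~\ref{cook}, it can be done in time
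polynomial in $\abs{e}+k$, uniformly in $e$ and in $k_0\le k$.

Hence there is a single polynomial-time one-tape machine $\mathsf M$ which, for
$X,Y\in\{0,1\}^{2s_k}$, accepts $\langle e,k_0,k,\kappa\rangle XY$ exactly in the
following two cases: $\kappa=\move$ and $(X,Y)\in R_k$, or $\kappa=\kil$ and
$X\notin P_k$. Here $P_k$ and $R_k$ are defined from the parameters $e,k_0$ found in
the input. Thus $\mathsf M$ depends on $m$ but not on these parameters.

Now let $e$ be the description of $\mathsf M$. The running time of $\mathsf M$ on
inputs of level $k+1$ is bounded by a polynomial in $k$ that does not depend on
$k_0$, whereas $\tau_k$ grows exponentially. Also
$m_k,m_{k+1}\le m(0)2^{k(k+1)/2}$. So if $k_0$ is large, then for every $k\ge k_0$
the size conditions hold and this running time is at most $\tau_k$. The two
equivalences follow from Theorem~\ref{cook}.
\end{proof}

We keep this choice of $e$ and $k_0$. For $w\in\Sigma_{k+1}$, let $\enc(w)$ be the
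word of $B$ idle cells with addresses $0,\dots,B-1$ and parent budget $b(w)$, whose
bits at the addresses $1,\dots,s'$ spell $w$. Extend $\enc$ to words by
concatenation. The budgets in a block telescope, so
\begin{equation}\label{budget}
  b(\enc(W))=b(W).
\end{equation}
Every $\enc(W)$ is legal. Conversely, by (F1), a legal word of idle cells with
addresses $0,\dots,B-1$ equals $\enc(w)$ for some $w\in\Sigma_{k+1}$.

A \textit{territory} is a word of locked cells with consecutive positions starting
at $0$, and with tags $\tL\cdots\tL\tH\tR\cdots\tR$, such that either its head is
opening and is its last cell, or its head is running and it has $2B$ cells. The
runs of $\tL$ and of $\tR$ may be empty.

\begin{lemma}\label{simulate}
Let $W$ and $W'$ be words over $\Sigma_{k+1}$.
\begin{enumerate}
  \item If $W$ and $W'$ are equivalent, then so are $\enc(W)$ and $\enc(W')$.
  \item $W$ is alive if and only if $\enc(W)$ is alive.
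\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to treat a pair $(X,Y)\in R_{k+1}$. By Lemma~\ref{diagonal} there
is $C$ making $\varphi_{\move}(X,Y,C)$ true. Using (M1) and (M2), turn $\enc(X)$ into
a territory with $o=x$ and $\kappa=\move$ that stores $X$, $Y$, and $C$. Run the test
by (M3). It ends with $r=0$ by \eqref{test}, so (M4) changes the orientation to $y$.
Now undo the test, and then undo (M2) and (M1). The bits that remain are the
$y$-bits. The letters of $Y$ have the same budgets as those of $X$, so the result is
$\enc(Y)$.

(2) Suppose that $W$ is not alive. By (1) we may assume that it has a factor
$X\in\Sigma_{k+1}^2\setminus P_{k+1}$. Choose $Y$ and $C$ making
$\varphi_{\kil}(X,Y,C)$ true. Lock $\enc(X)$ as above, with $o=x$ and $\kappa=\kil$,
and run the test. The head becomes faulty by (F3). Hence $\enc(W)$ is not alive.

Suppose now that $W$ is alive. Call a word \textit{regular} with \textit{reading}
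$W'$ if it arises from $\enc(W')$ by replacing some disjoint factors by territories,
subject to three conditions:
\begin{itemize}
  \item The static fields are unchanged.
  \item In each territory, the bits named by the orientation of its head are the
    bits of the replaced cells.
  \item A running head at time $t$ holds the register obtained from $r=0$ by $t$
    steps of the test on the bits of its territory.
\end{itemize}

We claim that a regular word with an alive reading is legal. The conditions on
addresses, parent budgets, and links are immediate, and (F1) and (F2) cannot occur.
If (F3) occurred, then $\varphi_{\kil}$ would be true of the stored bits by
\eqref{test}. Since $o=x$, the stored $X$ is a factor of the reading, and
$X\notin P_{k+1}$ by Lemma~\ref{diagonal}. This is impossible for an alive reading.

Next we consider the effect of a move on a regular word. A move of type (M1) or
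(M2), in either direction, creates or removes a territory of one cell, or lengthens
or shortens a territory by one cell. A move of type (M3) takes place inside one
territory. It preserves the third condition in either direction, because each step
of the test permutes the registers. So these moves preserve regularity and the
reading. If (M4) applies, then the stored pair $(X,Y)$ lies in $R_{k+1}$, by
\eqref{test} and Lemma~\ref{diagonal}. In particular, corresponding letters of $X$
and $Y$ have equal budgets. The test does not depend on the orientation. So the new
word is regular, and its reading differs from the old one by the exchange of $X$
and $Y$, which is a move of level $k+1$.

It follows that every word equivalent to $\enc(W)$ is regular, with a reading
equivalent to $W$. All such words are legal, and so $\enc(W)$ is alive.
\end{proof}

The next lemma concerns all alive words, including those that are not equivalent to
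any $\enc(W)$. It is what prevents the work space from contributing to the growth
rate.

\begin{lemma}\label{clean}
Every alive word $V$ over $\Sigma_k$ is equivalent to a word $V_1\enc(W)V_2$, where
$\abs{V_1},\abs{V_2}\le3B$ and $W$ is an alive word over $\Sigma_{k+1}$.
\end{lemma}

\begin{proof}
If $\abs{V}\le6B$, take $W$ empty. Otherwise $V$ consists of cells, since it is
legal. Divide its locked cells into maximal runs in which each cell other than the
last is right-linked. Positions increase by one along a run, so a run has at most
$2B$ cells.

Consider a run containing neither the first nor the last cell of $V$. Its first cell
is not left-linked, so it has position $0$ and its tag is not $\tR$. Its last cell is
not right-linked, so it is an opening head or has position $2B-1$, and its tag is not
$\tL$. The rule on adjacent tags now shows that the run contains exactly one head. An
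opening head is not right-linked and can only be last. Hence the run is a territory.

If its head is running, apply (M3) backwards until $t=0$. This is always possible,
since the steps of the test are invertible. The resulting word is legal because $V$
is alive, so $r=0$ by (F2). Therefore, in all cases, we can apply (M2) backwards
until the territory has one cell, and then apply (M1) backwards. The run becomes
idle, and no other cell changes.

After this has been done for all such runs, every cell is idle except possibly among
the first $2B$ and the last $2B$. Set aside these cells, and fewer than $B$ further
cells on each side, so that what remains consists of whole blocks with addresses
$0,\dots,B-1$. The remainder is legal, so it equals $\enc(W)$ for some $W$. It is a
factor of an alive word, so $W$ is alive by Lemma~\ref{simulate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{realize}]
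We attach free bits to the lowest level. The letters of the final system are the
pairs $(u,f)$ with $u\in\Sigma_{k_0}$ and $f\in\{0,1\}^{b(u)}$. A word of length two
is legal if its first components form a word of $P_{k_0}$. A move acts on the first
components by $R_{k_0}$ and leaves each $f$ in place. This is well defined, because
moves preserve the budget of each letter. Let $A$ be the algebra of this system.

For $k\ge k_0$, let $N_k(n)$ be the sum of $2^{b(V)}$ over the equivalence classes
of alive words $V$ over $\Sigma_k$ with $\abs{V}\le n$. Each class at level $k_0$
gives exactly $2^{b(V)}$ basis elements of $A$. Hence $\gamma_A=N_{k_0}$.

We first bound $\gamma_A$ from below. Take $w\in\Sigma_k$ with $b(w)=m_k$. As a word
of one letter it is alive. Encoding it $k-k_0$ times gives a word over
$\Sigma_{k_0}$ of length $L_k$, which is alive by Lemma~\ref{simulate} and has budget
$m_k$ by \eqref{budget}. Thus $A$ is infinite-dimensional, and
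\begin{equation}\label{lower}
  \log\gamma_A(L_k)\ge m_k .
\end{equation}

For the upper bound put $\sigma_k=s_k+m_k+1$. The sum of $2^{b(V)}$ over all words
$V$ over $\Sigma_k$ with $\abs{V}\le n$ is at most $2^{\sigma_kn}$. In particular,
$N_k(n)\le2^{\sigma_kn}$. In Lemma~\ref{clean}, the class of $V$ is determined by
$V_1$, $V_2$, and the class of $W$, by Lemma~\ref{simulate}~(1). Moreover
$b(V)=b(V_1)+b(W)+b(V_2)$. Consequently
\[
  N_k(n)\le2^{6B_k\sigma_k}\,N_{k+1}(\lfloor n/B_k\rfloor).
\]
Iterating, we obtain for all $k\ge k_0$ and all $n$
\begin{equation}\label{upper}
  \log\gamma_A(n)\le\sum_{j=k_0}^{k-1}6B_j\sigma_j+\sigma_k\lfloor n/L_k\rfloor .
\end{equation}

(1) The sequence $m(j)/2^j$ is nonincreasing. Let $\theta$ be its limit. Then
$m_k/L_k\to\theta$, and also $\sigma_k/L_k\to\theta$. Now \eqref{lower} gives
$\log\omega(A)\ge\theta$. Dividing \eqref{upper} by $n$ and letting $n\to\infty$ gives
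$\log\omega(A)\le\sigma_k/L_k$ for every $k$. Hence $\log\omega(A)=\theta$.

(2) Given $n$, choose $k$ with $L_{k-1}\le n<L_k$. Then $k=O(\sqrt{\log n})$. Since
$m$ is nondecreasing, \eqref{lower} and \eqref{upper} give
\[
  m_{k-1}\le\log\gamma_A(n)\le6kB_k(s_k+2)m_k .
\]
We also have $m_{k-1}\le m(\lfloor\log n\rfloor)\le m_k\le B_{k-1}m_{k-1}$. So
$\log\gamma_A(n)$ and $m(\lfloor\log n\rfloor)$ agree up to a factor $2^{O(k)}$, as
required.
\end{proof}

\section{Growth rate as a compression rate}\label{rate}

Let $A$ be an infinite-dimensional finitely presented graded algebra.
Replacements~\ref{repl} turn \eqref{ZT} into
\[
  Z_A(T)=\sum_{n=0}^\infty(\dim A_n)\,2^{-n/T}.
\]
By submultiplicativity $\dim A_n\ge\omega(A)^n$. So $Z_A(T)$ converges if and only if
$\log\omega(A)<1/T$.

The coefficients of the relations generate a finitely generated subfield of $K$. Such
a field has a presentation with computable operations and decidable equality
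\cite{FS56}, and dimensions do not change under field extension. Thus linear algebra
in each $A_n$ is effective. Call a monomial \textit{normal} if it is not a linear
combination in $A$ of lexicographically smaller monomials of the same degree. The
normal monomials form a decidable basis. Each one is specified by its degree and its
index within that degree, and fewer than $2^i$ words have complexity less than $i$.
Therefore
\begin{equation}\label{compress}
  \lim_{n\to\infty}\frac1n\max\{H(w)\mid w\text{ is normal of degree }n\}
  =\log\omega(A).
\end{equation}
We refer to this number as the \textit{compression rate} of $A$. The main theorem
identifies its possible values.

\begin{theorem}[growth rates]\label{main}
For every field $K$ and every real number $\alpha\ge1$, the following are equivalent.
\begin{enumerate}
  \item $\alpha$ is right-computable.
  \item $\alpha$ is the growth rate of an infinite-dimensional quadratic $K$-algebra.
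  \item $\alpha$ is the growth rate of a finitely presented monoid.
  \item $\alpha$ is the growth rate of a finitely presented $K$-algebra.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Then $\theta=\log\alpha$ is the infimum of a computable sequence
$g_0,g_1,\dots$ of positive rationals. Let $\theta_j$ be the least of $g_0$ and the
terms produced during the first $j$ steps of the computation of this sequence. Then
$\theta_j$ is computable in time polynomial in $j$, is nonincreasing, and tends to
$\theta$. Put
\[
  m(j)=\lceil\theta_j2^j\rceil .
\]
We have $m(j+1)\le\lceil2\theta_j2^j\rceil\le2m(j)$, so $m$ is an allowance, and
$m(j)/2^j\to\theta$. Theorem~\ref{realize} gives a system whose algebra $A$ has growth
rate $\alpha$. This proves (2).

To get (3), take the monoid generated by the letters of this system and one more
symbol $0$, with the relations \eqref{relations} and the relations making $0$
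absorbing. Its elements are $0$ and the classes of alive words. For $n\ge1$, its ball
of radius $n$ has $\gamma_A(n)+1$ elements.

Each of (2) and (3) implies (4). Finally, assume (4), and let $A$ be the algebra. As
above, we may work over a computable field. For $t\ge n$, let $I_t$ be the span of the
products $u\rho v$ of degree at most $t$, where $\rho$ is a defining relation and $u,v$
are monomials. Let $\gamma_t(n)$ be the dimension, modulo $I_t$, of the space of
polynomials of degree at most $n$ in the free algebra. This number is computable from
$(t,n)$, and it decreases to $\gamma_A(n)$ as $t\to\infty$. By \eqref{fekete},
$\alpha=\inf_{t\ge n\ge1}\gamma_t(n)^{1/n}$. Hence $\alpha$ is right-computable.
\end{proof}

\begin{remark}
The growth rate has to be prescribed at the critical temperature itself. One might
try instead to obtain it from a convergent partition function, using the free product
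$A'=A*K[x]$, as is done for groups in \cite{BO24}. Since
$1/Z_{A'}(T)=1/Z_A(T)-2^{-1/T}$, the critical temperature of $A'$ solves
$2^{-1/T}Z_A(T)=1$. The solution lies strictly inside the range of convergence of
$Z_A$. There the series has computable terms and a geometrically decaying tail. So
for a finitely presented graded $A$, the number $\omega(A')$ is always
computable.\qed
\end{remark}

The same construction controls subexponential growth. For an infinite-dimensional
algebra put
\[
  \beta(A)=\limsup_{n\to\infty}\frac{\log\log\gamma_A(n)}{\log n}\in[0,1].
\]
The corresponding invariants of multidimensional shifts of finite type were studied by
Meyerovitch \cite{M11}.

\begin{theorem}[growth exponents]\label{mainII}
A number $\beta\in[0,1]$ equals $\beta(A)$ for some infinite-dimensional finitely
presented graded algebra $A$ if and only if it is the upper limit of a computable
sequence of rationals. The algebra can be taken to be quadratic. If $\beta$ is
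computable, it can be chosen so that $\log\gamma_A(n)=n^{\beta+o(1)}$.
\end{theorem}

\begin{proof}
The condition is necessary because $\gamma_A$ is computable.

Conversely, let $\beta=\limsup_ir_i$, where $(r_i)$ is a computable sequence of
rationals in $[0,1]$. Let $t_i\ge1$ be the time needed to compute $r_0,\dots,r_i$.
Put $j_0=t_0$ and $j_{i+1}=\max\{(i+2)j_i,\,t_{i+1}\}$. Define $d(j)=0$ for
$j\le j_0$, and
\[
  d(j+1)-d(j)=\lfloor r_i(j+1)\rfloor-\lfloor r_ij\rfloor\in\{0,1\}
  \qquad(j_i\le j<j_{i+1}).
\]
Running the computation of $(r_i)$ for $j$ steps determines all $j_i\le j$ and the
corresponding $r_i$. Hence $m(j)=2^{d(j)}$ is a nondecreasing allowance.

Up to an error $o(1)$, the ratio $d(j)/j$ is a weighted average of the $r_i$ in which
the weight of each fixed term tends to zero. So $\limsup_jd(j)/j\le\beta$. On the
other hand, $d(j_{i+1})/j_{i+1}=r_i+O(1/i)$. Hence $\limsup_jd(j)/j=\beta$, and
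Theorem~\ref{realize}~(2) gives a quadratic algebra with $\beta(A)=\beta$. If $\beta$
is computable, we may take $r_i\to\beta$. Then $d(j)/j\to\beta$, which proves the last
assertion.
\end{proof}

\section{A fixed point theorem on growth rate}\label{fixed}

A graded algebra now has two compression rates attached to it. One is the rate
\eqref{compress} of its monomials. The other is the compression rate of the binary
expansion of that number. Tadaki's theorem lets us make the two equal.

\begin{theorem}[fixed point theorem on growth rate]\label{fp}
For every computable $r$ with $0<r<\Omega$, there is a quadratic algebra $A$ whose
compression rate $T=\log\omega(A)$ lies in $(0,1)$ and has the following properties.
\begin{enumerate}
  \item $Z(T)=r$.
  \item $\lim_{n\to\infty}H(T_n)/n=T$.
  \item $T$ is not computable, although the sequence $\dim A_n$ is computable.
\end{enumerate}
\end{theorem}

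\begin{proof}
On $(0,1]$ the series \eqref{ZT} is dominated termwise by the series for $\Omega$, and
every program is nonempty. So $Z$ is continuous and strictly increasing there, with
$Z(1)=\Omega$ and with limit $0$ at $0$. Hence $Z(T)=r$ for a unique $T\in(0,1)$. By
Theorem~\ref{tadaki}, this $T$ is right-computable, is not computable, and satisfies
(2). Apply Theorem~\ref{main} to $\alpha=2^T$.
\end{proof}

At the temperature $T=1$ the one-sided nature of Theorem~\ref{main} becomes visible.

\begin{corollary}
There is a quadratic algebra with growth rate $2^{1-\Omega}$. No finitely presented
algebra has growth rate $2^\Omega$.
\end{corollary}

\begin{proof}
Since $\Omega$ is left-computable and not computable, $1-\Omega$ is right-computable
and $\Omega$ is not.
\end{proof}

\section{Statistical mechanical interpretation: quantum spin chains}\label{spin}

Let $E=\C^d$, and let $h$ be a positive semidefinite operator on $E\otimes E$. The
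associated chain of $n$ sites with open ends has the Hamiltonian
\[
  \mathcal H_n=\sum_{i=1}^{n-1}h_{i,i+1}
\]
on $E^{\otimes n}$, where $h_{i,i+1}$ acts as $h$ on the sites $i$ and $i+1$. The
interaction $h$ is \textit{frustration-free} if $\ker\mathcal H_n\ne0$ for all $n$.
Its \textit{residual entropy} is then
\[
  S(h)=\lim_{n\to\infty}\frac1n\log\dim\ker\mathcal H_n .
\]

For a classical interaction, that is, for diagonal $h$, the number $2^{S(h)}$ is the
spectral radius of a matrix of zeros and ones, and so is an algebraic integer. The
ground state degeneracy of generic quantum interactions was studied in \cite{MFG10}.
It is also known that the spectral gap problem for quantum chains is undecidable
\cite{BCLP20}. The following theorem determines which numbers a single chain can have
as its residual entropy.

\begin{theorem}\label{chain}
The residual entropies of frustration-free interactions are exactly the nonnegative
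right-computable real numbers. Each of them is attained by an interaction with integer
matrix entries.
\end{theorem}

\begin{proof}
The summands of $\mathcal H_n$ are positive semidefinite. So $\ker\mathcal H_n$ is the
orthogonal complement of
\[
  \sum_{i=1}^{n-1}E^{\otimes(i-1)}\otimes\operatorname{im}h\otimes E^{\otimes(n-i-1)}.
\]
This subspace is the degree $n$ part of the ideal generated by $\operatorname{im}h$ in
the tensor algebra of $E$. Therefore $\dim\ker\mathcal H_n=\dim A_n$, where $A$ is the
quadratic algebra with relation space $\operatorname{im}h$. It follows that $S(h)$ exists
and equals $\log\omega(A)$. By Theorem~\ref{main} it is right-computable.

Conversely, let $\theta\ge0$ be right-computable. The proof of Theorem~\ref{main} gives a
system $(\Sigma,P,R)$ whose algebra is infinite-dimensional and has growth rate
$2^\theta$. Let $E$ have orthonormal basis $\Sigma$, and put
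\[
  h=\sum_{X\in\Sigma^2\setminus P}|X\rangle\langle X|
   +\sum_{(X,Y)\in R}\bigl(|X\rangle-|Y\rangle\bigr)\bigl(\langle X|-\langle Y|\bigr).
\]
This operator is positive semidefinite and has integer entries. Its image is spanned by
the relations \eqref{relations}. Hence $h$ is frustration-free and $S(h)=\theta$.
\end{proof}

In particular, each temperature $T\in(0,1)$ at which Tadaki's partition function takes a
computable value is the residual entropy of a nearest-neighbor spin chain.

\section{Concluding remarks}

We have characterized the growth rates of finitely presented graded algebras, of finitely
presented monoids, and of ground spaces of frustration-free chains. In each case the only
constraint is approximability from above. The number is built into the relations as a
compression rate, and a self-simulating presentation enforces its successive
approximations on larger and larger scales.

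Two related questions are not settled here. Our construction depends on the presence of
zero divisors, so it does not show that every right-computable number $\alpha\ge1$ is the
growth rate of a finitely presented group. We also make no claim that our algebras are
Koszul, so the results do not bear on the conjecture of Polishchuk and Positselski
\cite{PP05} that Koszul algebras have rational Hilbert series.

\begin{thebibliography}{99}

\bibitem{A85}
D.~J. Anick, Diophantine equations, Hilbert series, and undecidable spaces,
\textit{Ann. of Math.} 122 (1985), 87--112.

\bibitem{BCLP20}
J.~Bausch, T.~S. Cubitt, A.~Lucia, and D.~Perez-Garcia, Undecidability of the spectral
gap in one dimension, \textit{Phys. Rev. X} 10 (2020), 031038.

\bibitem{BZ21}
J.~Bell and E.~Zelmanov, On the growth of algebras, semigroups, and hereditary languages,
\textit{Invent. Math.} 224 (2021), 683--697.

\bibitem{BO24}
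C.~Bodart and D.~Osin, Finitely presented groups with transcendental spectral radius,
arXiv:2404.17840.

\bibitem{C75}
G.~J. Chaitin, A theory of program size formally identical to information theory,
\textit{J. Assoc. Comput. Mach.} 22 (1975), 329--340.

\bibitem{DRS12}
B.~Durand, A.~Romashchenko, and A.~Shen, Fixed-point tile sets and their applications,
\textit{J. Comput. System Sci.} 78 (2012), 731--764.

\bibitem{FS56}
A.~Fr\"ohlich and J.~C. Shepherdson, Effective procedures in field theory,
\textit{Philos. Trans. Roy. Soc. London Ser. A} 248 (1956), 407--432.

\bibitem{G01}
P.~G\'acs, Reliable cellular automata with self-organization,
\textit{J. Stat. Phys.} 103 (2001), 45--267.

\bibitem{G72}
V.~E. Govorov, Graded algebras, \textit{Math. Notes} 12 (1972), 552--556.

\bibitem{HM10}
M.~Hochman and T.~Meyerovitch, A characterization of the entropies of multidimensional
shifts of finite type, \textit{Ann. of Math.} 171 (2010), 2011--2038.

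\bibitem{IK14}
I.~Ivanov-Pogodaev and A.~Kanel-Belov, Construction of infinite finitely presented
nilsemigroup, arXiv:1412.5221.

\bibitem{KSV02}
A.~Yu. Kitaev, A.~H. Shen, and M.~N. Vyalyi, \textit{Classical and Quantum Computation},
American Mathematical Society, 2002.

\bibitem{K17}
D.~Ko\c{c}ak, Intermediate growth in finitely presented algebras,
\textit{Internat. J. Algebra Comput.} 27 (2017), 391--401.

\bibitem{L84}
D.~A. Lind, The entropies of topological Markov shifts and a related class of algebraic
integers, \textit{Ergodic Theory Dynam. Systems} 4 (1984), 283--300.

\bibitem{M11}
T.~Meyerovitch, Growth-type invariants for $\Z^d$ subshifts of finite type and
arithmetical classes of real numbers, \textit{Invent. Math.} 184 (2011), 567--589.

\bibitem{MFG10}
R.~Movassagh, E.~Farhi, J.~Goldstone, D.~Nagaj, T.~J. Osborne, and P.~W. Shor,
Unfrustrated qudit chains and their ground states,
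\textit{Phys. Rev. A} 82 (2010), 012318.

\bibitem{P94}
C.~H. Papadimitriou, \textit{Computational Complexity}, Addison-Wesley, 1994.

\bibitem{PP05}
A.~Polishchuk and L.~Positselski, \textit{Quadratic Algebras},
American Mathematical Society, 2005.

\bibitem{S80}
J.~B. Shearer, A graded algebra with a non-rational Hilbert series,
\textit{J. Algebra} 62 (1980), 228--231.

\bibitem{T02}
K.~Tadaki, A generalization of Chaitin's halting probability $\Omega$ and halting
self-similar sets, \textit{Hokkaido Math. J.} 31 (2002), 219--253.

\bibitem{T08}
K.~Tadaki, A statistical mechanical interpretation of algorithmic information theory,
arXiv preprint, January 2008.

\bibitem{U95}
V.~A. Ufnarovskij, Combinatorial and asymptotic methods in algebra, in
\textit{Algebra VI}, Encyclopaedia of Mathematical Sciences 57, Springer, 1995, 1--196.

\end{thebibliography}

\end{document}
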